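\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\Rt}{\operatorname{Re}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\dH}{\,d\mathcal H^1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}

\begin{document}
\title{\bf On simultaneous recovery of a conductive medium and its embedded obstacles at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study acoustic scattering in $\R^3$ by an inhomogeneous object with a conductive interface and unknown embedded obstacles, and we characterize the scatterers that have the same far-field pattern at one frequency. The data determine the obstacles and, up to the Liouville gauge transformation, their boundary condition, the interface conditions and the entire surrounding medium. The boundaries are Lipschitz, the transmission coefficient is $C^{1,1}$, the other coefficients are bounded and complex valued, and no contrast is assumed. The main ingredient is a support theorem for products of solutions, obtained from a maximum principle for the $\bar\pa$-equation of Faddeev's solutions. It also gives global uniqueness for bounded complex potentials in the three-dimensional Calder\'on problem with data on an arbitrary boundary patch.
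\end{abstract}

\section{Introduction}

This paper deals with the recovery of a penetrable object, together with the impenetrable obstacles hidden in it, from acoustic waves of a single frequency. The question arises in nondestructive testing and medical imaging, where the material surrounding a defect is usually as unknown as the defect itself.

Let $D,D_b\subset\R^3$ be bounded open sets with Lipschitz boundaries such that $\ov{D_b}\subset D$ and $\R^3\setminus\ov{D_b}$ is connected. The obstacle $D_b$ may be empty or have several components. Fix a wave number $k>0$. For the incident wave $u^i=e^{ikx\cdot d}$, $d\in\mathbb S^2$, the total fields $u=u^i+u^s$ and $v$ satisfy
\begin{equation}\label{model}
\left\{\begin{array}{ll}
\Delta u+k^2u=0&\text{in }\R^3\setminus\ov D,\\
\operatorname{div}(\lambda\nabla v)+k^2nv=0&\text{in }D\setminus\ov{D_b},\\
u=v,\quad \pa_\nu u=\lambda\pa_\nu v+\gamma v&\text{on }\pa D,\\
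\pa_\nu v+\beta v=0&\text{on }\Gamma_b,\\
v=0&\text{on }\pa D_b\setminus\ov{\Gamma_b},\\
\lim_{r\to\infty}r(\pa_ru^s-iku^s)=0,&r=|x|.
\end{array}\right.
\end{equation}
Here $\nu$ is the exterior normal of $D$ or $D_b$, and $\Gamma_b$ is a relatively open subset of $\pa D_b$ whose relative boundary has surface measure zero. Sound-soft, sound-hard, impedance and mixed obstacles are all included. Throughout, $\lambda$ is the restriction of a positive $C^{1,1}$ function on $\R^3$, and $n,\gamma,\beta$ are bounded and measurable with $\I n\ge0$, $\I\gamma\le0$ and $\I\beta\ge0$. We put $\lambda=n=1$ outside $\ov D$. The far-field pattern is defined by
\[
u^s(x)=\frac{e^{ikr}}{4\pi r}\big\{u_\infty(\hat x;d)+O(r^{-1})\big\},\qquad \hat x=x/r,
\]
and the inverse problem asks what $u_\infty$ determines.

Uniqueness of a penetrable interface goes back to Isakov \cite{Is90} and Kirsch and Kress \cite{KK}. Conductive interfaces were treated in \cite{He,GK}, and embedded objects in \cite{YZZ}. The work closest to ours is that of Wu and Yang \cite{WY}. For $C^{2,\alpha}$ interfaces, and under a contrast condition on $\lambda$ or $n$, they determined $D$ regardless of its contents. With enough smoothness they also determined the values \emph{on $\pa D$} of $\lambda$ and of
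\begin{equation}\label{inv}
\sigma:=\gamma-\tfrac12\pa_\nu\lambda,\qquad a:=\frac{\Delta\sqrt\lambda}{\sqrt\lambda}-\frac{k^2n}{\lambda}.
\end{equation}
If $\lambda=1$ near $\pa D$, they recovered the derivatives of $n$ on $\pa D$ up to order two. They reached $D_b$ only when $\lambda\equiv1$ and $n$ is a quadratic polynomial.

Other results on the contents of $D$ also require additional information. The medium is known in \cite{KP,LZ}, an interval of frequencies is used in \cite{Ha,LL}, and the obstacle has a special geometry in \cite{Li}. In the plane, a sound-soft obstacle and a real $C^{1,\alpha}$ potential were recently recovered together in \cite{LLO}. The difficulty in $\R^3$ is that $\pa D_b$ is an inaccessible boundary, as in the Calder\'on problem with local data. That problem was solved in the plane in \cite{IUY}, and its linearization was treated in \cite{DKSU,BLU}. In 2026, Uhlmann and Wang \cite{UW} recovered a potential near the measured patch of a strictly convex domain in $\R^3$, under smoothness and support assumptions. A preprint of OpenAI \cite{OA} then announced uniqueness from one patch for smooth metrics and conductivities at zero frequency, and Chen, Jiang, Liu and Tao \cite{CJLT} treated smooth real potentials on a given manifold. These results do not cover rough or absorbing media, or unknown interfaces.

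We give a necessary and sufficient condition for two scatterers to have the same far-field pattern (Theorem \ref{main}). The data determine $D_b$, its sound-soft part, the function $a$ \emph{everywhere} outside $D_b$, the jump of $\lambda$, the surface density $\sigma$, and the reduced impedance
\begin{equation}\label{imp}
\widetilde\beta:=\beta-\frac{\pa_\nu\lambda}{2\lambda}\qquad\text{on }\Gamma_b.
\end{equation}
They determine nothing more. In particular, if $\lambda$ is known or constant and no piece of $\pa D$ is transparent, the whole scatterer is determined (Corollary \ref{cor1}). To our knowledge, the simultaneous recovery of $D_b$ and $n\in L^\infty$ is new even for $\lambda\equiv1$ and $\gamma\equiv0$. The proof also settles the local Calder\'on problem in $\R^3$ for bounded complex potentials (Corollary \ref{cor2}).

The new tool is a support theorem. The reduction to it by a Kelvin transform, and the use of a Phragm\'en--Lindel\"of argument, follow the treatment of the linearized problem in \cite{DKSU}. There the exponential solutions are holomorphic in the complex frequency, which is no longer true with a potential. We use instead the $\bar\pa$-equation of Beals and Coifman and of Henkin and Novikov \cite{BC,HN}. Its right-hand side involves only frequencies with the same real part, and we show that it is small on average over analytic discs; averaging in the frequency was used for another purpose in \cite{HT}. This gives a maximum principle in the real parts of the frequencies. The final Laplace transform argument is the one familiar from the local Borg--Marchenko theorem \cite{Be}. Equality of Green operators is then propagated as in \cite{LU,OA}, and the interface coefficients are found with point sources as in \cite{Is90,WY}. No theorem from the 2026 preprints is used.

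Section \ref{s2} proves the support theorem. In Section \ref{s31} we use it to continue the equality of two media across a surface. Section \ref{s32} contains the uniqueness theorem and its consequences.

\section{Analysis of exponentially growing solutions}\label{s2}

Let $B_r$ be the ball of radius $r$ about the origin and let $e=(0,0,1)$. The dot product on $\C^3$ is bilinear, and $\hat h(\xi)=\int e^{-i\xi\cdot x}h\,dx$. We write $X\asymp Y$ if $X/Y$ lies between two positive constants. This section is devoted to the following result.

\begin{theorem}\label{support}
Let $q_1,q_2\in L^\infty(\R^3;\C)$ vanish outside $B_1$, and put $f=q_1-q_2$ and $K=\{x\in B_1:x_3<1-\delta_0\}$, where $0<\delta_0<1$. Suppose that
\begin{equation}\label{hyp}
\Big|\int fu_1u_2\,dx\Big|\le C\big(\|u_1\|_{H^1(K)}\|u_2\|_{H^1(B_1)}+\|u_1\|_{H^1(B_1)}\|u_2\|_{H^1(K)}\big)
\end{equation}
for all $u_m\in H^2(B_2)$ with $\Delta u_m=q_mu_m$ in $B_2$, $m=1,2$. Then $f=0$ a.e.\ in a neighborhood of $e$.
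\end{theorem}

We first recall Faddeev's solutions for $q\in\{q_1,q_2\}$. Let $\cN=\{\zeta\in\C^3\setminus\{0\}:\zeta\cdot\zeta=0\}$. For $\zeta=\rho+i\eta\in\cN$, let $g_\zeta$ be the inverse Fourier transform of $1/P_\zeta$, where
\[
P_\zeta(\xi)=|\xi|^2-2i\zeta\cdot\xi=|\xi+\eta|^2-|\rho|^2-2i\rho\cdot\xi .
\]
The zero set $S_\zeta$ of $P_\zeta$ is a circle of radius $|\rho|$. As $\xi$ runs over $S_\zeta$, the vector $\zeta+i\xi$ runs over the points of $\cN$ with real part $\rho$. In cylindrical coordinates about the axis of this circle, with angle $\theta$,
\begin{equation}\label{jac}
d\xi=\frac{d\theta\,d(\Rt P_\zeta)\,d(\I P_\zeta)}{4|\rho|},\qquad\text{so that}\qquad \delta(P_\zeta)\,d\xi=\frac{d\mathcal H^1|_{S_\zeta}}{4|\rho|^2}.
\end{equation}
Here $\delta$ is the Dirac measure on $\C$ and $\mathcal H^1$ is arc length. A residue calculation in the direction of $\rho$ gives
\begin{equation}\label{fad}
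e^{\zeta\cdot x}g_\zeta(x)=\frac1{4\pi|x|}-\frac1{8\pi^2}\int_0^1\!\!\int_{S_\zeta}e^{t(\zeta+i\xi)\cdot x}\dH(\xi)\,dt .
\end{equation}
The right-hand side depends only on $\rho$, and it does so smoothly.

By \cite{SU}, $\|g_\zeta*h\|_{L^2(B_3)}\le C|\rho|^{-1}\|h\|_{L^2}$ if $|\rho|\ge1$ and $h$ vanishes outside $B_1$. For large $|\rho|$ the equation $\psi+g_\zeta*(q\psi)=1$ therefore has a unique solution $\psi(\cdot,\zeta)\in L^2(B_3)$. It is smooth in $\zeta$ by \eqref{fad}. The function $u(x,\zeta)=e^{\zeta\cdot x}\psi(x,\zeta)$ solves $\Delta u=qu$ in $B_3$, and
\begin{equation}\label{cgo}
\|\psi-1\|_{L^2(B_3)}\le C|\rho|^{-1},\qquad\|\psi\|_{H^1(B_1)}\le C|\rho|,
\end{equation}
where the second bound is Caccioppoli's inequality.

The identity in the next lemma is the $\bar\pa$-equation of \cite{BC,HN}. What matters here is the estimate.

\begin{lemma}\label{dbar}
Let $\zeta(s)\in\cN$ be holomorphic for $|s|\le2$, with $\tau/A\le|\rho(s)|\le A\tau$. If $\tau$ is large, then
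\[
\bar\pa_su(x,\zeta(s))=\int_{S_{\zeta(s)}}\Theta(s,\xi)\,u(x,\zeta(s)+i\xi)\dH(\xi),
\]
where $c(s):=\int_{S_{\zeta(s)}}|\Theta(s,\xi)|\dH(\xi)$ satisfies
\begin{equation}\label{small}
\int_{|s|<1}\frac{c(s)}{|s|}\,d^2s\le C\tau^{-1/2}\log\tau .
\end{equation}
The constant and the lower bound for $\tau$ depend only on $A$ and $q$.
\end{lemma}

\begin{proof}
The function $P=P_{\zeta(s)}(\xi)$ is holomorphic in $s$, with $\pa_sP=-2i\zeta'\cdot\xi$, and it is a submersion in $\xi$ near its zeros. Pulling back the identities for $1/w$ and $\log|w|$ on $\C$, we obtain
\begin{equation}\label{pull}
\bar\pa_s\frac1P=\pi\,\ov{\pa_sP}\,\delta(P),\qquad\Delta_s\log|P|=2\pi|\pa_sP|^2\delta(P)
\end{equation}
as distributions in $(s,\xi)$. Differentiating the equation for $\psi$ and using \eqref{jac} gives
\[
\bar\pa_s\psi+g_\zeta*(q\,\bar\pa_s\psi)=\int_{S_\zeta}\Theta\,e^{i\xi\cdot x}\dH,\qquad
\Theta=-\frac{i\,\ov{\zeta'}\cdot\xi}{16\pi^2|\rho|^2}\,\widehat{q\psi}(\xi).
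\]
By \eqref{fad}, $g_\zeta=e^{i\xi\cdot x}g_{\zeta+i\xi}$ for $\xi\in S_\zeta$. Hence the solution with right-hand side $e^{i\xi\cdot x}$ is $e^{i\xi\cdot x}\psi(x,\zeta+i\xi)$, and the identity follows.

If $h$ vanishes outside $B_1$, then $\int_S|\hat h|^2\dH\le C\|h\|_{L^2}^2$ for every circle $S$. Indeed, $|\hat h|^2\le C|\hat h|^2*|\hat\chi|$ for a cutoff $\chi$ equal to one on $B_1$, and the integrals of $|\hat\chi|$ over circles are uniformly bounded. For $|s|\le1$ we have $|\zeta'|\le C\tau$, and $|\xi|\le2A\tau$ on $S_\zeta$. The Cauchy--Schwarz inequality and \eqref{cgo} thus give
\[
c\le c_0+C\tau^{-1/2},\qquad c_0(s):=|\rho|^{-2}\int_{S_\zeta}|\zeta'\cdot\xi|\,|\hat q|\dH\le C\tau^{1/2}.
\]
They also give, by \eqref{jac} and \eqref{pull},
\[
c_0^2\le\frac{2\pi}{|\rho|}\int|\hat q|^2|\pa_sP|^2\delta(P)\,d\xi=\frac{\Delta_sN}{|\rho|},\qquad N(s):=\int_{|\xi|<3A\tau}|\hat q|^2\log|P|\,d\xi .
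\]
We claim that $|N|\le C\log\tau$. Where $|P|\ge1$ this follows from $\hat q\in L^2$ and $|P|\le C\tau^2$. Where $|P|<1$ it follows from $\hat q\in L^\infty$ and \eqref{jac}. Testing $\Delta_sN\ge0$ with a cutoff now yields $\int_{|s|<1}c_0^2\,d^2s\le C\tau^{-1}\log\tau$. To get \eqref{small}, use the pointwise bound on $c_0$ for $|s|<1/\tau$ and the $L^2$ bound for $|s|\ge1/\tau$.
\end{proof}

Let $u_m(x,\zeta)$ be the solution associated with $q_m$. For $Z=(\zeta_1,\zeta_2)\in\cN^2$ put
\[
I(Z)=\int f(x)u_1(x,\zeta_1)u_2(x,\zeta_2)\,dx .
\]
We say that $Z$ \emph{lies over} $(p,\mu)\in\R^3\times(0,\infty)$ if the real parts of $\zeta_1,\zeta_2$ are
\[
\rho_1=p+\tfrac12\mu e,\qquad\rho_2=-p+\tfrac12\mu e .
\]
When both $|\rho_m|$ are large, let $M(p,\mu)$ be the maximum of $|I|$ over the compact set of pairs lying over $(p,\mu)$. The function $M$ is continuous, and \eqref{cgo} gives
\begin{equation}\label{triv}
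M(p,\mu)\le Ce^{\mu}.
\end{equation}
Our aim is to improve this exponent uniformly as $|p|\to\infty$.

An \emph{admissible disc of size $\tau$} is a holomorphic map $Z(s)\in\cN^2$, $|s|\le2$, such that $Z(s)$ lies over some point $(p(s),\mu(s))$ and $\tau/A\le|\rho_m(s)|\le A\tau$ for $m=1,2$. The functions $p(s)$ and $\mu(s)$ are harmonic. The following lemma is our maximum principle.

\begin{lemma}\label{maxp}
Let $Z(s)$ be an admissible disc of size $\tau$. Let $\varphi$ be real and smooth on $|s|\le1$, with
\[
M(p(s),\mu(s))\le e^{\varphi(s)},\qquad|I(Z(0))|=e^{\varphi(0)},\qquad-Ad\le\Delta\varphi\le-d<0 .
\]
Then $d\le\tau^{-1/4}$, provided $\tau\ge\tau_0(A,q_1,q_2)$.
\end{lemma}

\begin{proof}
If $d>1$, replacing $s$ by $s/\sqrt d$ reduces us to $d=1$, which the conclusion excludes. So assume $d\le1$. Choose $h$ holomorphic with $\Rt h=\varphi$ on $|s|=1$. By comparison,
\[
\tfrac14d(1-|s|^2)\le\varphi-\Rt h\le\tfrac14A .
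\]
Hence $G(s)=I(Z(s))e^{-h(s)}$ satisfies $|G|\le1$ on $|s|=1$ and $|G(0)|\ge e^{d/4}$.

Apply Lemma \ref{dbar} to each factor in $I$, and call the resulting functions $c_1,c_2$. The substitution $\zeta_m\mapsto\zeta_m+i\xi$ does not change the real parts, so
\[
|\bar\pa_sG|\le(c_1+c_2)Me^{-\Rt h}\le e^{A/4}(c_1+c_2).
\]
The Cauchy--Pompeiu formula and \eqref{small} give $e^{d/4}\le1+C\tau^{-1/2}\log\tau$.
\end{proof}

We first improve \eqref{triv} when $p/\mu$ stays bounded.

\begin{lemma}\label{cone}
Assume \eqref{hyp}. For each compact set $\mathcal K\subset\R^3\setminus\{\pm e/2\}$ there is $\delta>0$ such that $M(\mu\omega,\mu)\le e^{(1-\delta)\mu}$ for all $\omega\in\mathcal K$ and all large $\mu$.
\end{lemma}

\begin{proof}
Let $\cG$ be the open set of points $\omega\ne\pm e/2$ that have a neighborhood on which such an estimate holds. It suffices to show that $\cG=\R^3\setminus\{\pm e/2\}$. For small $|\omega|$, \eqref{hyp} and \eqref{cgo} give
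\[
M(\mu\omega,\mu)\le C\mu^2\exp\big((1-\delta_0/2+2|\omega|)\mu\big),
\]
so $0\in\cG$.

\emph{Step 1: transversal directions.} Let $Z$ lie over $X=(p,\mu)$, and set
\[
T_Z=\{(W_1,W_2)\in\C^6:\ \zeta_1\cdot W_1=\zeta_2\cdot W_2=0,\ W_1+W_2\in\C e\}.
\]
Let $\nu=(\nu',\nu'')\in\R^3\times\R$ satisfy $\nu'\ne0$ and $\nu\cdot X=0$. Suppose that
\begin{equation}\label{char}
\tfrac12\nu'\cdot(W_1-W_2)+\nu''e\cdot(W_1+W_2)=0\qquad\text{on }T_Z.
\end{equation}
We claim that $p\cdot e=0$ and that $\nu'$ is parallel to $e$.

Put $\nu_1=\nu'/2+\nu''e$ and $\nu_2=-\nu'/2+\nu''e$. By \eqref{char} there are $v\in\C^2\times\{0\}$ and $\varkappa_m\in\C$ with $\nu_m=\varkappa_m\zeta_m+v$. Thus
\[
\varkappa_m\zeta_m=Y_m+iJ,\qquad Y_m=\nu_m-\Rt v,\quad J=-\I v .
\]
These vectors have square zero, so $Y_m\perp J$ and $|Y_m|=|J|$. Since $Y_1-Y_2=\nu'\ne0$, we have $J\ne0$, and $\rho_m$ lies in the span of $Y_m$ and $J$. Let $\Pi$ be the orthogonal projection onto $J^\perp$. Then $\Pi e=e$ and $\Pi\rho_m=t_mY_m$ with $t_m$ real. Moreover
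\[
0=\nu\cdot X=\nu_1\cdot\rho_1+\nu_2\cdot\rho_2=(t_1+t_2)|J|^2 .
\]
Therefore $\mu e=t_1(Y_1-Y_2)=t_1\nu'$ and $2\Pi p=t_1(Y_1+Y_2)$. These two vectors are orthogonal because $|Y_1|=|Y_2|$, and the claim follows.

\emph{Step 2: a Hopf-type argument.} Let $\omega_*\ne\pm e/2$ lie on the boundary of an open ball contained in $\cG$. Assume that $\omega_*\cdot e\ne0$, or that the normal to the ball at $\omega_*$ is not parallel to $e$. We show that $\omega_*\in\cG$.

After shrinking the ball, we may assume that its closure, except possibly $\omega_*$, lies in $\cG$. Let $\omega_0$ be its center and $r$ its radius, and put
\[
\phi(p,\mu)=r^2-|p/\mu-\omega_0|^2-(\mu-1)^2,\qquad X_*=(\omega_*,1).
\]
The vector $\nu=\nabla\phi(X_*)$ is orthogonal to $X_*$. By Step 1, \eqref{char} fails for every $Z$ over $X_*$.

The first two components of $\zeta_1+\zeta_2$ define a holomorphic map $\cN^2\to\C^2$. It is a submersion at each such $Z$, since $\zeta_1\cdot e$ and $\zeta_2\cdot e$ are not both zero, and the kernel of its differential is $T_Z$. We take discs in its fibers. By the implicit function theorem and compactness, there is a small closed ball $O$ about $X_*$ with the following property. Every pair over a point of $O$ is the center of an admissible disc of size $1$, lying over points $X(s)$, such that
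\[
|\nabla_s\phi(X(s))|\ge c>0,\qquad|\nabla_sX|+|\Delta_s\phi(X(s))|\le C\qquad(|s|\le1),
\]
with uniform constants. For a large fixed $\Lambda$, the function $\Psi=e^{\Lambda\phi}-1$ then satisfies $\Delta_s\Psi(X(s))\asymp1$.

For $X=(p,\mu)\in O$ and large $t$, set
\[
H_t(X)=t^{-1}\log M(tX)-\mu+\varepsilon\Psi(X).
\]
Let $O'$ be the open ball concentric with $O$ of half the radius. On the compact set $(O\setminus O')\cap\{\phi\ge0\}$ we have $p/\mu\in\cG$. Hence $t^{-1}\log M(tX)-\mu$ has a negative upper bound near this set for all large $t$. On the rest of $O\setminus O'$, the function $\Psi$ has a negative upper bound and \eqref{triv} applies. We may therefore fix $\varepsilon,\varepsilon'>0$ so that $H_t\le-\varepsilon'$ on $O\setminus O'$ for all large $t$.

Suppose that $\max_OH_t>-\varepsilon'$. The maximum is then attained at some $X\in O'$. Choose $Z$ over $X$ with $|I(tZ)|=M(tX)$, and let $Z(s)$ be the disc centered at $Z$. For a small fixed $r_0$, the disc $tZ(r_0s)$ stays over $tO$. Lemma \ref{maxp} applies to it with $\tau=t$ and
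\[
\varphi(s)=t\Big(\max_OH_t+\mu(r_0s)-\varepsilon\Psi(X(r_0s))\Big),\qquad-\Delta\varphi\asymp t .
\]
This is impossible for large $t$. Hence $H_t\le-\varepsilon'$ on all of $O$. Since $\Psi(X_*)=0$, it follows that $\omega_*\in\cG$.

\emph{Step 3.} Each of the two sets $\{\pm\omega\cdot e>0\}\setminus\{\pm e/2\}$ is connected and meets $\cG$. If $\cG$ had a boundary point in one of them, the largest ball in $\cG$ about a nearby point of $\cG$ would contradict Step 2. So both sets lie in $\cG$.

If the plane $\omega\cdot e=0$ contained points outside $\cG$, let $\omega_*$ be one nearest to the origin. A small ball centered on the segment $[0,\omega_*]$ and having $\omega_*$ on its boundary lies in $\cG$. Its normal at $\omega_*$ is orthogonal to $e$, which again contradicts Step 2.
\end{proof}

For $|p|\gg\mu$ we need explicit discs. Along a disc we write $\ell(s)=\log|p(s)|$.

\begin{lemma}\label{discs}
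Let $L_0$ be sufficiently large, and let $L$ be sufficiently large in terms of $L_0$. Every pair over a point $(p,\mu)$ with $|p|\ge L\mu$ is the center of an admissible disc of size $|p|$ on which $\mu(s)/\mu$ and $|p(s)|/|p|$ lie in $[3/4,5/4]$, and on which one of the following holds:
\begin{itemize}
\item[(a)] $\mu(s)$ is constant, $|\nabla\ell|\asymp1$ and $|\Delta\ell|\le CL_0\mu/|p|$;
\item[(b)] $|\nabla\mu(s)|=\mu/8$ and $|\nabla\ell|+|\Delta\ell|\le C/L_0$.
\end{itemize}
All constants are absolute.
\end{lemma}

\begin{proof}
Write $z=\zeta_1+\zeta_2=\mu e+iy$ and $w=(\zeta_1-\zeta_2)/2$, so that $\Rt w=p$ and $|w|\asymp|p|$.

Suppose first that $|y|\le L_0\mu$. For $\alpha,\alpha'\in\C^2$ define
\[
\alpha\circ\alpha'=\big(\alpha_1\alpha_1'-\alpha_2\alpha_2',\ i(\alpha_1\alpha_1'+\alpha_2\alpha_2'),\ \alpha_1\alpha_2'+\alpha_2\alpha_1'\big).
\]
This is the product of two linear forms, under a linear identification of $\C^3$ with the binary quadratic forms. Hence every vector is such a product, $|\alpha\circ\alpha'|\asymp|\alpha||\alpha'|$, and $\cN$ consists of the nonzero squares $\alpha^2=\alpha\circ\alpha$. We can thus write
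\begin{equation}\label{spin}
\zeta_1=\tfrac14(\alpha_++\alpha_-)^2,\qquad\zeta_2=-\tfrac14(\alpha_+-\alpha_-)^2,\qquad|\alpha_+|\ge|\alpha_-| .
\end{equation}
Then $z=\alpha_+\circ\alpha_-$ and $w=(\alpha_+^2+\alpha_-^2)/4$. Replacing $\alpha_\pm$ by $e^{\pm t/2}\alpha_\pm$ keeps $z$ fixed and replaces $w$ by
\begin{equation}\label{conic}
\tfrac14(e^t\alpha_+^2+e^{-t}\alpha_-^2).
\end{equation}
Take $t=s/100$. We have $|\alpha_-^2|\le C|z|\le CL_0\mu$. Since $\alpha_+^2\in\cN$, we also have $|\Rt(e^t\alpha_+^2)|=e^{\Rt t}|\Rt\alpha_+^2|$. Consequently $\ell(s)=\ell(0)+\Rt s/100+O(L_0\mu/|p|)$ in $C^2$, which gives (a).

Suppose next that $|y|>L_0\mu$, so that $|z\cdot z|\asymp|y|^2$. Let $\Sigma_vx=x-2(x\cdot v)v/(v\cdot v)$ be the complex reflection along $v$. For $|t|\le c|y|$, with $c$ a small absolute constant, put
\[
z_t=z+te,\qquad\varkappa_t=\Big(\frac{z_t\cdot z_t}{z\cdot z}\Big)^{1/2},\qquad Q_t=\varkappa_t\,\Sigma_{z+z_t/\varkappa_t}\Sigma_z ,
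\]
where $\varkappa_0=1$. The matrices $Q_t$ are bounded and holomorphic in $t$, they preserve $\cN$, and they satisfy $Q_0=\mathrm{Id}$ and $Q_tz=z_t$. Take $Z(s)=(Q_t\zeta_1,Q_t\zeta_2)$ with $t=\mu s/8$. Then $\mu(s)=\mu(1+\Rt s/8)$, and Cauchy's estimate gives $|\nabla p(s)|\le C|p|\mu/|y|\le C|p|/L_0$. Since $p(s)$ is harmonic, (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Put $\vartheta=(\mu/|p|)^{1/2}$ and
\[
b_0=\sqrt\mu-|p|^{-1/8},\qquad b_1=\mu\big(\log|p|-\tfrac12\log\mu-\vartheta\big).
\]
Along an admissible disc $\mu(s)$ is harmonic, so
\begin{align*}
\Delta b_0&=-\tfrac14\mu^{-3/2}|\nabla\mu|^2+\tfrac18|p|^{-1/8}\big(\Delta\ell-\tfrac18|\nabla\ell|^2\big),\\
\Delta b_1&=-\big(\tfrac12+\tfrac34\vartheta\big)\frac{|\nabla\mu|^2}{\mu}+\big(2+\tfrac32\vartheta\big)\nabla\mu\cdot\nabla\ell+\mu\big(1+\tfrac12\vartheta\big)\Delta\ell-\tfrac14\mu\vartheta|\nabla\ell|^2 .
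\end{align*}
Consider the discs of Lemma \ref{discs}, with $\mu\ge2$. First fix $L_0$ so large that in case (b)
\[
-\Delta b_0\asymp\sqrt\mu,\qquad-\Delta b_1\asymp\mu .
\]
In case (a) we have $\Delta\ell=O(L_0\vartheta^2)$ and $\vartheta\le CL^{-1/2}$. So we can then fix $L\ge3$ so large that in case (a)
\[
-\Delta b_0\asymp|p|^{-1/8},\qquad-\Delta b_1\asymp\mu\vartheta .
\]

Let $\delta$ be given by Lemma \ref{cone} for $\mathcal K=\{L\le|\omega|\le2L\}$. For $\varepsilon>0$ and a large $\mu_0$, consider
\[
b=(1-\delta)\mu+b_0+\varepsilon b_1\qquad\text{on}\qquad\mathcal R=\{\mu\ge\mu_0,\ |p|\ge L\mu\}.
\]
On each of our discs, $-\Delta b\asymp d$ for some number $d\ge c|p|^{-1/8}$. The constants here do not depend on $\varepsilon$ or $\mu_0$.

On $\mathcal R$ we have $b_1\ge0$. By Lemma \ref{cone} and \eqref{triv}, there is therefore a constant $C_0$, independent of $\varepsilon$, such that
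\[
Me^{-b}\le C_0\qquad\text{on the part of $\mathcal R$ where $\mu\le2\mu_0$ or $|p|\le2L\mu$}.
\]
Also $b_1\ge\mu(\frac12\log|p|-1)$, so \eqref{triv} shows that $Me^{-b}\to0$ at infinity in $\mathcal R$.

Suppose that $Me^{-b}$ exceeds $C_0$ somewhere in $\mathcal R$. It then attains its maximum at a point with $\mu>2\mu_0$ and $|p|>2L\mu$. Choose $Z$ over this point with $|I(Z)|=M$. The disc of Lemma \ref{discs} centered at $Z$ stays over $\mathcal R$. Lemma \ref{maxp}, with $\varphi=b+\log\max_{\mathcal R}(Me^{-b})$, gives $c|p|^{-1/8}\le|p|^{-1/4}$. This is false if $\mu_0$ was chosen large, and that choice does not depend on $\varepsilon$. Hence $Me^{-b}\le C_0$ on $\mathcal R$. Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{gain}
M(p,\mu)\le Ce^{(1-\delta/2)\mu}\qquad\text{on }\mathcal R .
\end{equation}

Now fix $\xi'\in\R^2$ and $\mu\ge\mu_0$, and factor $z=(i\xi',\mu)$ as $\alpha_+\circ\alpha_-$. Letting $t\to+\infty$ in \eqref{spin}--\eqref{conic} produces pairs with $\zeta_1+\zeta_2=z$ and $|p|\to\infty$. Along these pairs $I\to\int fe^{z\cdot x}dx$ by \eqref{cgo}. With $F(x_3)=\int f(x',x_3)e^{i\xi'\cdot x'}dx'$, estimate \eqref{gain} shows that
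\[
\int_{1-\delta/2}^1F(x_3)\,e^{\mu(x_3-1+\delta/2)}\,dx_3
\]
is bounded as $\mu\to+\infty$. As a function of $\mu$, this integral is entire of exponential type and is bounded for $\Rt\mu\le0$. By the Phragm\'en--Lindel\"of principle in the two remaining quadrants it is bounded on $\C$. It is thus constant, and it tends to zero as $\mu\to-\infty$. Therefore $F=0$ a.e.\ on $(1-\delta/2,1)$. Since $\xi'$ is arbitrary, $f=0$ a.e.\ in $\{x_3>1-\delta/2\}$.
\end{proof}

\section{The inverse problem}

We now compare two scatterers $(D_m,\lambda_m,\gamma_m,n_m,D_b^m,\Gamma_b^m,\beta_m)$, $m=1,2$. We first show how their equality propagates across a surface, and then derive the global result.

\subsection{Continuation across an interface}\label{s31}

For a single scatterer, let $V$ consist of the functions that belong to $H^1(B_r\setminus\ov{D_b})$ for all large $r$ and vanish on $\pa D_b\setminus\ov{\Gamma_b}$. Let $V^c$ consist of those with bounded support. The weak form of \eqref{model} is $\fa(u,\phi)=0$ for all $\phi\in V^c$, where
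\[
\fa(u,\phi)=\int_{\R^3\setminus\ov{D_b}}(\lambda\nabla u\cdot\nabla\phi-k^2nu\phi)\,dx+\int_{\pa D}\gamma u\phi\,ds-\int_{\Gamma_b}\lambda\beta u\phi\,ds .
\]
Extend $a$ by $-k^2$ outside $D$. An integration by parts gives, in the notation \eqref{inv} and \eqref{imp},
\begin{equation}\label{liou}
\begin{split}
\fa(u,\phi)={}&\int_{\R^3\setminus(\pa D\cup\ov{D_b})}\big(\nabla(\sqrt\lambda u)\cdot\nabla(\sqrt\lambda\phi)+a\lambda u\phi\big)dx\\
&+\int_{\pa D}\sigma u\phi\,ds-\int_{\Gamma_b}\widetilde\beta\lambda u\phi\,ds .
\end{split}
\end{equation}

Local solutions have the unique continuation property in connected open subsets of $\R^3\setminus\ov{D_b}$. Indeed, off $\pa D$ the function $\sqrt\lambda u$ solves a Schr\"odinger equation with a bounded potential. If $u$ vanishes on one side of a piece of $\pa D$, then \eqref{liou} shows that this equation also holds across that piece.

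The sign conditions, Rellich's lemma and the Fredholm alternative now give well-posedness in the usual way (see \cite{CK}). For each bounded functional $F$ on some $H^1(B_r\setminus\ov{D_b})$ there is a unique radiating $RF\in V$ with $\fa(RF,\phi)=\langle F,\phi\rangle$ for all $\phi\in V^c$. The operator $R$ is continuous and symmetric: $\langle F',RF\rangle=\langle F,RF'\rangle$.

For the two scatterers, let $E$ be the unbounded component of $\R^3\setminus(\ov{D_b^1}\cup\ov{D_b^2})$. Let $ds_m$ be surface measure on $\pa D_m$, and put
\[
\kappa=\sqrt{\lambda_1/\lambda_2}.
\]
We say that the scatterers \emph{agree} in an open set $O\subset E$ if $\kappa$ has a locally Lipschitz representative in $O$ and
\[
a_1=a_2\ \text{ a.e.\ in }O,\qquad\sigma_1ds_1=\kappa^2\sigma_2ds_2\ \text{ in }O.
\]
By \eqref{liou}, we then have $\fa_1(u,\phi)=\fa_2(\kappa u,\kappa\phi)$ for $\phi$ compactly supported in $O$. We shall also use the condition
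\begin{equation}\label{green}
R_2F=\kappa R_1(\kappa F)\ \text{ in }O\qquad\text{for all }F\in C_0^\infty(O).
\end{equation}
If $O'\subset O$ is bounded and open and $\kappa\in W^{1,\infty}(O')$, then \eqref{green} extends to all $F\in H^1(O')'$. This is because $C_0^\infty(O')$ is dense in that dual space, by reflexivity and the Hahn--Banach theorem.

A \emph{cell} is an open cylinder $B$ divided by a Lipschitz graph $\Gamma$ into two Lipschitz domains $B^+$ and $B^-$.

\begin{proposition}\label{cross}
Let $B$ be a cell with $\ov B\subset E$ such that each $B\cap\pa D_m$ is either empty or equal to $\Gamma$. Suppose that $a_1=a_2$ in $B^+$ and that \eqref{green} holds with $O=B^+$. Then:
\begin{itemize}
\item[(i)] $\kappa$ is Lipschitz in $B$;
\item[(ii)] $\sigma_1ds_1=\kappa^2\sigma_2ds_2$ in $B$;
\item[(iii)] $a_1=a_2$ near every point of $\Gamma$ that lies on the boundary of a ball contained in $B^+$.
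\end{itemize}
\end{proposition}

\begin{proof}
Put $\sigma_m=0$ on $\Gamma$ if $B\cap\pa D_m=\emptyset$. Let $\lambda_m^\pm$ be positive $C^{1,1}$ functions on $\ov B$ that equal $\lambda_m$ in $B^\pm$. Let $\omega$ be a positive Lipschitz function on $\ov B$ that equals $\kappa$ in $B^+$. Define
\[
\fb_1=\fa_1,\quad\fb_2(u,\phi)=\fa_2(\omega u,\omega\phi),\qquad T_1=R_1,\quad T_2F=\omega^{-1}R_2(\omega^{-1}F).
\]
The operators $T_m:H^1(B)'\to H^1(B)$ are bounded and symmetric. For $\phi\in H^1(B)$ with compact support in $B$,
\[
\fb_m(T_mF,\phi)=\langle F,\phi\rangle,\qquad T_m\big(\fb_m(\phi,\cdot)\big)=\phi .
\]
Moreover $T_1F=T_2F$ in $B^+$ for all $F\in H^1(B^+)'$.

Set $l_1=(\lambda_1^-)^{1/2}$, $l_2=\omega(\lambda_2^-)^{1/2}$ and $\fd=\fb_1-\fb_2$. In \eqref{liou} the integrals over $B^+$ cancel, so
\begin{equation}\label{diff}
\begin{split}
\fd(u,\phi)={}&\int_{B^-}\big(\nabla(l_1u)\cdot\nabla(l_1\phi)-\nabla(l_2u)\cdot\nabla(l_2\phi)\big)dx\\
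&+\int_{B^-}(a_1l_1^2-a_2l_2^2)u\phi\,dx+\int_\Gamma(\sigma_1-\omega^2\sigma_2)u\phi\,ds .
\end{split}
\end{equation}

Fix $x_0\in\Gamma$ and $\chi\in C_0^\infty(B)$ with $\chi=1$ in a ball $B'$ about $x_0$. Given $v_m\in H^2(B^-)$, choose $\phi_m\in H^1(B)$ with compact support in $B$ and equal to $\chi v_m/l_m$ in $B^-$. Put
\[
h_m=1_{B^-}\,l_m(-\Delta+a_m)(\chi v_m),\qquad r_m=T_mh_m,\qquad F_m=\fb_m(\phi_m,\cdot)-h_m .
\]
Then $\|r_m\|_{H^1(B)}\le C\|h_m\|_{L^2}$ and $T_mF_m=\phi_m-r_m$. The functional $F_m$ annihilates every element of $H^1(B)$ that vanishes in $B^+$, so it belongs to $H^1(B^+)'$. Hence $\langle F_2,T_1F_1\rangle=\langle F_2,T_2F_1\rangle=\langle F_1,T_2F_2\rangle$. We expand both ends, using
\[
\fb_2(\phi_2,r_1)=\langle h_1,\phi_2\rangle-\fd(\phi_2,r_1),\qquad\fb_1(\phi_1,r_2)=\langle h_2,\phi_1\rangle+\fd(\phi_1,r_2),
\]
and obtain
\begin{equation}\label{key}
\fd(\phi_1,\phi_2)=\fd(\phi_1,r_2)+\fd(\phi_2,r_1)+\int_{B^-}(h_2r_1-h_1r_2)\,dx .
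\end{equation}
All three assertions follow from this identity.

(i) Take $\omega=(\lambda_1^+/\lambda_2^+)^{1/2}$. Let $x_j\in B^+$ be the point at distance $1/j$ from $x_0$ in the direction of the axis of $B$, and let $v_1=v_2=v=|x-x_j|^{-1}$. On $\ov{B^-}$ we have $|x-x_j|\asymp|x-x_0|+1/j$. Since $v$ is harmonic in $B^-$, it follows that
\[
\|v\|_{L^2(B^-)}+\|h_m\|_{L^2}\le C,\qquad\|\nabla v\|_{L^2(B^-)}^2\asymp j,\qquad\|v\|_{L^2(\Gamma)}^2\asymp\log j .
\]
Now \eqref{diff} and \eqref{key} give
\[
\int_{B^-}\Big(\frac{l_1}{l_2}-\frac{l_2}{l_1}\Big)\chi^2|\nabla v|^2dx=O(j^{1/2}).
\]
Outside any neighborhood of $x_0$, $\nabla v$ stays bounded. Hence $l_1(x_0)=l_2(x_0)$. As $x_0$ is arbitrary, $\kappa$ has no jump on $\Gamma$, which proves (i).

(ii) We may now take $\omega=\kappa$. Then $l_1=l_2$ in $B^-$, and the gradient terms in \eqref{diff} disappear. With the same $v$ and $g=(\sigma_1-\kappa^2\sigma_2)/l_1^2$, identity \eqref{key} gives
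\[
\int_\Gamma g\chi^2v^2ds=O(\sqrt{\log j}).
\]
If $x_0$ is a Lebesgue point of $g$, summation over dyadic annuli shows that $\int_\Gamma|g-g(x_0)|v^2ds=o(\log j)$. Therefore $g(x_0)=0$.

(iii) By (i) and (ii), $\fd(u,\phi)=\int_{B^-}(a_1-a_2)l_1^2u\phi\,dx$. Let $\Delta v_m=a_mv_m$ in $B^-$, and write $K'=B^-\setminus\ov{B'}$. Then $\|h_m\|_{L^2}\le C\|v_m\|_{H^1(K')}$, and \eqref{key} yields
\begin{equation}\label{loc}
\Big|\int_{B^-}(a_1-a_2)v_1v_2\,dx\Big|\le C\big(\|v_1\|_{H^1(K')}\|v_2\|_{H^1(B^-)}+\|v_1\|_{H^1(B^-)}\|v_2\|_{H^1(K')}\big).
\end{equation}
Choose coordinates in which the touching ball is $B_\varrho$ and $x_0=\varrho e$. The inversion $y=\varrho x/|x|^2$ maps $B^-$ into $B_1$ and $x_0$ to $e$. It maps $K'$ into $\{y_3<1-\delta_0\}$ for some $\delta_0>0$. Define $q_m(y)=\varrho^{-2}|x|^4a_m(x)$ on the image of $B^-$, and $q_m=0$ elsewhere. If $u_m\in H^2(B_2)$ solves $\Delta u_m=q_mu_m$, then $v_m(x)=|x|^{-1}u_m(y)$ solves $\Delta v_m=a_mv_m$ in $B^-$, and
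\[
\int_{B^-}(a_1-a_2)v_1v_2\,dx=\varrho^{-1}\int(q_1-q_2)u_1u_2\,dy .
\]
Thus \eqref{loc} implies \eqref{hyp}, and Theorem \ref{support} proves (iii).
\end{proof}

\subsection{Uniqueness of the inverse problem}\label{s32}

We can now state and prove the main result. The quantities $a_m,\sigma_m,\widetilde\beta_m$ are those in \eqref{inv} and \eqref{imp}, with $\lambda_m=1$ and $a_m=-k^2$ outside $\ov{D_m}$.

\begin{theorem}\label{main}
Let $k>0$, and let two scatterers satisfy the assumptions following \eqref{model}. Then $u_\infty^1(\hat x;d)=u_\infty^2(\hat x;d)$ for all $\hat x,d\in\mathbb S^2$ if and only if the following three conditions hold:
\begin{itemize}
\item[(i)] $D_b^1=D_b^2=:D_b$, $\ov{\Gamma_b^1}=\ov{\Gamma_b^2}$, and $\widetilde\beta_1=\widetilde\beta_2$ a.e.\ on this part of $\pa D_b$;
\item[(ii)] $a_1=a_2$ a.e.\ in $\R^3\setminus\ov{D_b}$;
\item[(iii)] $\kappa=\sqrt{\lambda_1/\lambda_2}$ has a continuous representative in $\R^3\setminus\ov{D_b}$, and $\sigma_1ds_1=\kappa^2\sigma_2ds_2$ as measures.
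\end{itemize}
\end{theorem}

\begin{proof}
We use the following elementary fact. If a function is locally Lipschitz with bounded gradient on both sides of a cell, then it has one-sided limits that are continuous along $\Gamma$. If these limits coincide on a dense subset of $\Gamma$, the function is Lipschitz in the cell.

Assume (i)--(iii). Applying this fact across $\pa D_2\setminus\pa D_1$ and then across $\pa D_1$, we see that $\kappa$ is Lipschitz. Also $V_1=V_2$, and $\fa_1(u,\phi)=\fa_2(\kappa u,\kappa\phi)$ by \eqref{liou}. Multiplication by $\kappa$ therefore maps the total fields of the first scatterer to those of the second. Since $\kappa=1$ far away, the far-field patterns coincide.

Conversely, assume that the far-field patterns coincide. Let $O_0$ be the exterior of a closed ball containing $\ov{D_1}\cup\ov{D_2}$. By Rellich's lemma, the total fields $u_m(\cdot;d)$ coincide in $O_0$. For $F\in C_0^\infty(O_0)$, the mixed reciprocity relation \cite{CK} says that the far-field pattern of $R_mF$ in the direction $-d$ is $\int Fu_m(\cdot;d)\,dx$. A second use of Rellich's lemma gives \eqref{green} in $O_0$.

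\emph{Step 1. If the scatterers agree in a connected open set $W$ with $O_0\subset W\subset E$, then \eqref{green} holds in $W$.} For $F\in C_0^\infty(O_0)$, the difference $R_2F-\kappa R_1(\kappa F)$ solves the homogeneous equation of the second scatterer in $W$. It vanishes in $O_0$, hence in $W$. By symmetry, for $F\in C_0^\infty(W)$ the same difference vanishes in $O_0$. It again solves the homogeneous equation in $W$, so it vanishes in $W$.

\emph{Step 2. Propagation in $E$.} Let $N$ be the set of points of $\pa D_1\cap\pa D_2$ having no neighborhood in which $\pa D_1$ and $\pa D_2$ coincide. This set is closed. It is nowhere dense in $\pa D_1$, because an open piece of $\pa D_1$ contained in $\pa D_2$ is also open in $\pa D_2$, by invariance of domain. Removing $N$ from a cell adapted to $\pa D_1$ thus leaves a connected dense set. Consequently $U=E\setminus N$ is connected. Each point of $U\cap(\pa D_1\cup\pa D_2)$ lies on the graph of a cell $B\subset U$ with the geometry required in Proposition \ref{cross}.

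Consider the points of $U$ near which the scatterers agree, and let $W$ be the component of this open set that contains $O_0$. By Step 1, \eqref{green} holds in $W$. We claim that $W=U$.

Suppose that $\pa W\cap U$ contains a point outside $\pa D_1\cup\pa D_2$. Take a point of $W$ very close to it, and the largest open ball in $W$ about that point. The boundary sphere contains some $x_0\in\pa W$, which lies in $U\setminus(\pa D_1\cup\pa D_2)$. Apply Proposition \ref{cross} to a small cell at $x_0$ whose graph is a piece of this sphere. The scatterers then agree near $x_0$, a contradiction. Hence $\pa W\cap U\subset\pa D_1\cup\pa D_2$.

Now suppose that $x_0\in\pa W\cap U$, and take a cell $B\subset U$ at $x_0$ adapted to the interfaces. The connected sets $B^\pm$ do not meet $\pa W$, so one of them, say $B^+$, lies in $W$. The largest ball in $B^+$ about a point close to $x_0$ touches $\Gamma$. By Proposition \ref{cross}, the scatterers agree near the point of contact. Thus $B^-$ meets $W$, and so $B^-\subset W$. Together with parts (i) and (ii) of the proposition, this shows that the scatterers agree in $B$, again a contradiction. Therefore $W=U$.

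The fact recalled at the beginning of the proof now shows that $\kappa$ is locally Lipschitz across $N$, so $\kappa\in W^{1,\infty}(E)$. Since $N$ has Lebesgue measure zero, \eqref{green} holds in $E$.

\emph{Step 3. The obstacles.} Suppose that $D_b^1\ne D_b^2$. The sets $\R^3\setminus\ov{D_b^m}$ are connected, so after exchanging the indices if necessary there is a point in $(\pa E\cap\pa D_b^1)\setminus\ov{D_b^2}$. Take a cell $B$ at this point, with closure disjoint from $\ov{D_b^2}$, such that $B^-=B\cap D_b^1$ and $B^+\subset E$. By moving and shrinking the cell, we may assume that $\Gamma\subset\Gamma_b^1$ or that $\Gamma\cap\ov{\Gamma_b^1}=\emptyset$. Choose $\phi\in C_0^\infty(B)$ not identically zero on $\Gamma$, and define $F\in H^1(B^+)'$ by
\[
\kappa F=\fa_1(\phi,\cdot)\ \text{ in the first case},\qquad F=\phi\,ds|_\Gamma\ \text{ in the second}.
\]
Then $R_1(\kappa F)$ equals $\phi$ in the first case and $0$ in the second. By \eqref{green}, the function $w=R_2F\in H^1(B)$ equals $\kappa\phi$, respectively $0$, in $B^+$.

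Let $B''\subset B$ be a ball centered on $\Gamma$ and disjoint from the support of $\phi$. In the connected set $B^-\cup B''$, the function $w$ solves the homogeneous equation of the second scatterer, and it vanishes in $B''\cap B^+$. Hence $w=0$ in $B^-$. In the first case, taking traces gives $\phi=0$ on $\Gamma$. In the second case $w=0$ in $B$, so $F=0$. Both conclusions are false. Thus $D_b^1=D_b^2$ and $E=\R^3\setminus\ov{D_b}$.

\emph{Step 4. The boundary conditions.} For $u\in V_1^c$, apply \eqref{green} to the functional defined by $\kappa F=\fa_1(u,\cdot)$. This gives $R_2F=\kappa u$, so $\kappa u\in V_2^c$ and hence $u\in V_2^c$. By symmetry $V_1^c=V_2^c$, which means that $\ov{\Gamma_b^1}=\ov{\Gamma_b^2}$. The equation for $R_2F$ then reads
\[
\fa_2(\kappa u,\kappa\phi)=\fa_1(u,\phi),\qquad u,\phi\in V_1^c .
\]
Insert \eqref{liou}. The gradient terms cancel, and we already know that $a_1=a_2$. The remaining surface measures are carried by the disjoint compact sets $\pa D_1\cup\pa D_2$ and $\pa D_b$. Hence $\sigma_1ds_1=\kappa^2\sigma_2ds_2$, including on $N$, and $\widetilde\beta_1=\widetilde\beta_2$.
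\end{proof}

The set $D$ itself cannot be determined without some condition, because adding to it a region of background medium changes nothing. Call $x_0\in\pa D$ \emph{transparent} if there is a ball $B$ about $x_0$ such that $\lambda=1$ and $\sigma=0$ on $B\cap\pa D$ and $a=-k^2$ in $B$.

\begin{corollary}\label{cor1}
Suppose that the far-field patterns coincide, that $\R^3\setminus\ov{D_m}$ is connected, and that $\pa D_m$ has no transparent point, $m=1,2$. Then, in addition to (i) and (ii) of Theorem \ref{main},
\[
D_1=D_2=:D,\qquad\lambda_1=\lambda_2\ \text{ and }\ \sigma_1=\sigma_2\ \text{ on }\pa D .
\]
If moreover $\lambda_1=\lambda_2$ in $D\setminus\ov{D_b}$, or if each $\lambda_m$ is constant there, then $\lambda_1=\lambda_2$, $n_1=n_2$, $\gamma_1=\gamma_2$ and $\beta_1=\beta_2$.
\end{corollary}

\begin{proof}
By parts (ii) and (iii) of Theorem \ref{main}, any point of $\pa D_1\setminus\ov{D_2}$ would be transparent. So the connected unbounded set $\R^3\setminus\ov{D_2}$ does not meet $\pa D_1$, and $\ov{D_1}\subset\ov{D_2}$. By symmetry $D_1=D_2$. Since $\kappa=1$ outside $D$, part (iii) gives the identities on $\pa D$. The last assertion follows from \eqref{inv} and \eqref{imp}.
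\end{proof}

The same continuation argument applies to boundary measurements.

\begin{corollary}\label{cor2}
Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain, and let $\Sigma\subset\pa\Omega$ be nonempty and relatively open. Let $a_1,a_2\in L^\infty(\Omega;\C)$ be such that $0$ is not a Dirichlet eigenvalue of $-\Delta+a_m$, and let $\Lambda_m$ be the Dirichlet-to-Neumann maps. If $\Lambda_1g=\Lambda_2g$ on $\Sigma$ for all $g\in H^{1/2}(\pa\Omega)$ supported in $\Sigma$, then $a_1=a_2$ a.e.\ in $\Omega$.
\end{corollary}

\begin{proof}
Let $R_m$ be the Dirichlet inverse of $-\Delta+a_m$. Choose a cell with $B^-=B\cap\Omega$ and $\Gamma\subset\Sigma$, and a point $x_0\in\Gamma$ touched by a ball in $B^+$. Take $\chi$ as in the proof of Proposition \ref{cross}. If $\Delta v_m=a_mv_m$ in $B^-$, then
\[
w_m=\chi v_m-R_m(-\Delta+a_m)(\chi v_m)
\]
is a solution in $\Omega$ whose trace is supported in $\Sigma$. Green's formula and the hypothesis give $\int_\Omega(a_1-a_2)w_1w_2\,dx=0$, which implies \eqref{loc}. As before, $a_1=a_2$ in $O_0=\Omega\cap\widetilde B$ for a small cell $\widetilde B$ at $x_0$.

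By uniqueness for the Cauchy problem, solutions of the two equations with the same Dirichlet data supported in $\Sigma$ coincide in $O_0$. Green's formula then gives $\pa_\nu R_1F=\pa_\nu R_2F$ on $\Sigma$ for $F\in C_0^\infty(O_0)$. Uniqueness for the Cauchy problem now yields $R_1F=R_2F$ in $O_0$. Proposition \ref{cross} and Steps 1 and 2 above use only that $R_m$ is a bounded symmetric inverse. They therefore apply with $E=\Omega$, $\kappa=1$ and no interfaces.
\end{proof}

\begin{remark}
The ambiguity in Theorem \ref{main} really occurs. Replace $\lambda$ by any positive $C^{1,1}$ function with the same values on $\pa D$, and define new $n,\gamma,\beta$ so that $a,\sigma,\widetilde\beta$ are unchanged. The sign conditions are preserved, and so is the far-field pattern.

Each of the two contrast conditions in \cite{WY} excludes transparent points. The identities obtained there for $a$ and for the derivatives of $n$ on $\pa D$ are boundary values of Theorem \ref{main}(ii). In one respect we assume more than \cite{WY}: there $D$ and $\lambda|_{\pa D}$ are recovered for $\lambda\in C^1$, whereas we take $\lambda\in C^{1,1}$ so that $a$ is bounded. Our argument does not give interior uniqueness for $\lambda\in C^1$, and estimate \eqref{small} is specific to three dimensions.
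\end{remark}

\end{document}
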